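\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathbf X}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\conv}{{\rm conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Polars of random sets and a Brunn principle of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We strengthen the random Blaschke--Santal\'o inequality of
Cordero-Erausquin, Fradelizi, Paouris and Pivovarov. For every radial
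measure with decreasing density and every symmetric set of coefficients,
sampling from a Euclidean ball is extremal for a stochastic dominance of
higher order. Ordinary stochastic dominance is shown to fail in this
generality. The ball is also extremal for nonlinear combinations of
independent polars. This yields the Lutwak--Zhang inequality, with its
equality cases, for all $p>-1$. The proofs rest on an extension of Brunn's
principle, obtained by adapting Royen's Laplace transform argument.
\end{abstract}

\section{Introduction}

The Blaschke--Santal\'o inequality bounds the product $|K|\,|K^\circ|$, for
a symmetric convex body $K\subset\R^n$, by its value at the Euclidean ball.
Cordero-Erausquin, Fradelizi, Paouris and Pivovarov \cite{CEFPP} discovered
that it is the limit of an inequality for finite samples: for independent
random vectors with densities at most one, the expected measure of
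$(\conv\{\pm X_1,\dots,\pm X_N\})^\circ$ is largest when each $X_i$ is
uniform on the centered ball $D_n$ of volume one. We show that the ball
solves two larger families of extremal problems. Throughout, $n\ge2$, and a
measure on $\R^n$ is called \emph{radially decreasing} if it has the form
$d\nu=\rho(|x|)\,dx$ with $\rho:(0,\infty)\to[0,\infty)$ decreasing.
Monotonicity is meant in the wide sense. For convex hulls, our result reads
as follows.

\begin{theorem}\label{thm:hull}
Let $N\ge2$, $t\ge0$, and let $\nu$ be radially decreasing. For independent
random vectors $X_1,\dots,X_N$ with densities at most one, put
$$K=\conv\{\pm X_1,\dots,\pm X_N\},\qquad
S(x)=\#\{i:|\ip{X_i}{x}|\le1\}.$$
Then both
$$\EE\,\big(\nu(K^\circ)-t\big)_+^{N-1}\qquad\text{and}\qquad
\EE\int_{\R^n}\big(S(x)-t\big)_+^{n-1}\,d\nu(x)$$
are largest when all the $X_i$ are uniform on $D_n$.
\end{theorem}

Since $K^\circ=\{S=N\}$, the second quantity equals $\EE\,\nu(K^\circ)$ at
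$t=N-1$, which is the case treated in \cite{CEFPP}. At $t=0$ both
quantities expand into products of indicator functions, to which the
rearrangement inequality of Rogers \cite{Rogers} and
Brascamp--Lieb--Luttinger \cite{BLL} applies. For general $t$, such an
expansion with positive coefficients is not available. Our main point is
that finitely many positive derivatives of the test function are enough.

We need some notation for the general statement. Let $\mathcal P_n$ be the
set of probability measures on $\R^n$ with density at most one. We write
$\X=[X_1\cdots X_N]$ for a random $n\times N$ matrix whose columns are
independent with laws in $\mathcal P_n$, and $\Z$ for such a matrix with
columns uniform on $D_n$. The main theorem of \cite{CEFPP} states that, for
an unconditional convex body $C\subset\R^N$ and a radially decreasing $\nu$,
\begin{equation}\label{eq:oldexp}
\EE\,\nu((\X C)^\circ)\le\EE\,\nu((\Z C)^\circ),
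\end{equation}
and that, under the further assumption that $\rho^{-1/(n+1)}$ is convex,
\begin{equation}\label{eq:olddist}
\PP\big[\nu((\X C)^\circ)\ge t\big]\le\PP\big[\nu((\Z C)^\circ)\ge t\big]
\qquad(t>0).
\end{equation}
See \cite{PP12,PP17} for the surrounding theory.

For $k\ge1$, let $\F_k$ be the class of continuous functions
$\Psi:[0,\infty)\to[0,\infty)$ such that
$$\Delta_{h_1}\cdots\Delta_{h_j}\Psi\ge0\qquad
(1\le j\le k,\ h_1,\dots,h_j\ge0),$$
where $\Delta_h\Psi(t)=\Psi(t+h)-\Psi(t)$. We set $\Psi(\infty)=\sup\Psi$.
For smooth $\Psi$ the condition says that $\Psi',\dots,\Psi^{(k)}\ge0$. The
class $\F_k$ contains the positive integer powers, and it contains
$(\cdot-t)_+^q$ for all $t\ge0$ and all real $q>0$ with $q\ge k-1$. Testing
against $\F_1$ is ordinary stochastic dominance, and testing against $\F_2$
is the increasing convex order. We can now state our main theorem.

\begin{theorem}\label{thm:main}
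Let $d\nu=\rho(|x|)\,dx$ be radially decreasing.
\begin{itemize}
\item[(i)] Let $C\subset\R^N$ be a symmetric compact convex set of
dimension $k\ge1$. For every $\Psi\in\F_k$,
\begin{equation}\label{eq:main1}
\EE\,\Psi\big(\nu((\X C)^\circ)\big)\le\EE\,\Psi\big(\nu((\Z C)^\circ)\big).
\end{equation}
If $\rho=\rho_1+\dots+\rho_m$, where each $\rho_j\ge0$ is decreasing and
$\rho_j^{-1/(n+1)}$ is convex, then \eqref{eq:main1} also holds for every
$\Psi\in\F_m$.
\item[(ii)] Split $\X$ into blocks $\X^1,\dots,\X^m$ of $N_1,\dots,N_m$
columns, and split $\Z$ in the same way. Let $C_j\subset\R^{N_j}$ be
nonempty symmetric compact convex sets, and let
$g_j:[0,\infty)\to[0,\infty]$ be decreasing and right-continuous. For every
$\Psi\in\F_n$,
\begin{equation}\label{eq:main2}
\EE\int\Psi\Big(\sum_{j=1}^m g_j\big(h_{\X^jC_j}(x)\big)\Big)d\nu(x)\le
\EE\int\Psi\Big(\sum_{j=1}^m g_j\big(h_{\Z^jC_j}(x)\big)\Big)d\nu(x),
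\end{equation}
where $h_K$ is the support function of $K$.
\end{itemize}
\end{theorem}

Each part contains \eqref{eq:oldexp}, and the case $m=1$ of (i) is
\eqref{eq:olddist}. Theorem~\ref{thm:hull} follows by taking for $C$ the
unit ball of $\ell_1^N$ in (i), and $N_j=1$, $C_j=[-1,1]$, $g_j=1_{[0,1)}$
in (ii). Note that the order required in (ii) depends neither on $N$ nor
on $m$.

It was left open in \cite{CEFPP} whether the convexity assumption on $\rho$
is needed for an inequality in distribution. For symmetric $C$, it cannot
be dropped.

\begin{theorem}\label{thm:counter}
Let $n\ge2$ and $N=n+2$. There are a symmetric convex body $C\subset\R^N$,
a vector $v\in\R^n$ and $\eps>0$ such that \eqref{eq:olddist} fails for
some $t$ when $\rho=1_{(0,1/2]}+\eps1_{(0,2]}$ and all the $X_i$ are
uniform on $D_n+v$.
\end{theorem}

So $\F_m$ cannot be replaced by $\F_{m-1}$ in (i) when $m=2$. The example
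also applies to \cite[Theorem 4.2(i)]{CEFPP}, which compares densities with
their rearrangements for symmetric $C$. Our body $C$ is not unconditional,
and we do not decide whether \eqref{eq:olddist} holds for all decreasing
$\rho$ in the unconditional case. Nor do we claim that the order $k$ in (i)
is optimal. The order $n$ in (ii) is optimal in the plane
(Remark~\ref{rem:plane}).

One application of \eqref{eq:oldexp} in \cite{CEFPP} is the inequality of
Lutwak and Zhang \cite{LZ}. For $\mu\in\mathcal P_n$ and $p>-1$ let
$$\|x\|_{\mu,p}=\Big(\int|\ip yx|^p\,d\mu(y)\Big)^{1/p},\qquad
Z_p^\diamondsuit(\mu)=\{x:\|x\|_{\mu,p}\le1\},$$
with the geometric mean at $p=0$. For $p\ge1$ this is the polar $L_p$
centroid body. For $p<1$ it need not be convex, and after normalization
these sets lead to the intersection body as $p\to-1$; see \cite{APPS}.
Part (ii) gives the inequality on the whole scale.

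\begin{theorem}\label{thm:LZ}
Let $-1<p<\infty$ and $\mu\in\mathcal P_n$, and let $\lambda_{D_n}$ be the
uniform measure on $D_n$. Then
$$|Z_p^\diamondsuit(\mu)|\le|Z_p^\diamondsuit(\lambda_{D_n})|,$$
with equality if and only if $\mu$ is uniform on a centered ellipsoid of
volume one.
\end{theorem}

The closest earlier work is that of Adamczak, Paouris, Pivovarov and
Simanjuntak \cite{APPS}. They extended \eqref{eq:oldexp} to star-shaped
sets, and obtained this inequality and its empirical versions for
$0\le p<1$, and for $-1<p<0$ \emph{when $n/|p|$ is an integer}. Yaskin
\cite{Yaskin} treated symmetric star bodies close to the ball. Integer
exponents are also assumed in the recent moment inequalities of Paouris,
Pivovarov and Simanjuntak \cite{PPS} for the number of sample points in
Gaussian slabs. For a single slab, (ii) gives their comparison with the
ball for every real exponent $q\ge n-1$. To our knowledge,
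Theorem~\ref{thm:LZ} was open for the remaining $p\in(-1,0)$.

After the preliminaries in \S2, we prove the Brunn principle of finite
order in \S3. The identity behind it is modelled on Royen's proof of the
Gaussian correlation inequality \cite{Royen,LM}. In \S4 we combine it with
the sliding argument of \cite{Rogers,BLL} to prove Theorem~\ref{thm:main}.
The counterexample is constructed in \S5, and \S6 contains the
applications, including Theorem~\ref{thm:LZ}.

\section{Preliminaries}

We write $|\cdot|$ for the Euclidean norm and for Lebesgue measure in the
appropriate dimension. The unit ball $B_2^n$ has volume $\omega_n$, so that
$D_n$ has radius $r_n=\omega_n^{-1/n}$. Symmetric means symmetric about the
origin. We have $h_K(x)=\sup_{y\in K}\ip xy$ and $K^\circ=\{h_K\le1\}$, and
$h_{AC}(x)=h_C(A^Tx)$ for a matrix $A$. For a symmetric convex body, the
Blaschke--Santal\'o inequality reads $|K||K^\circ|\le\omega_n^2$, with
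equality only for ellipsoids (see \cite{MP}). We use it only for the
equality case of Theorem~\ref{thm:LZ}.

Following Kanter \cite{Kanter}, with a slight restriction, we call a
function $u$ on $\R^k$ \emph{unimodal} if
\begin{equation}\label{eq:unimodal}
u(x)=\int_\Omega1_{K_\omega}(x)\,d\pi(\omega),
\end{equation}
where $\pi$ is a finite measure, the sets $K_\omega$ are closed, convex and
symmetric (possibly empty), and the integrand is jointly measurable. A
bounded nonnegative function which is even, upper semicontinuous and
quasi-concave is unimodal, by the layer-cake formula. So is the integral,
against a finite measure, of a uniformly bounded measurable family of such
functions. Our examples come from the following form of Brunn's theorem.

\begin{lemma}\label{lem:brunn}
Let $K\subset\R^k\times\R^l$ be closed, convex and symmetric, with bounded
projection on $\R^l$. Then $x\mapsto|\{y:(x,y)\in K\}|$ is bounded, even,
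upper semicontinuous and quasi-concave.
\end{lemma}

Here quasi-concavity follows from the Brunn--Minkowski inequality, and
semicontinuity from Fatou's lemma. For the last assertion of
Theorem~\ref{thm:main}(i), and only there, we need a deeper fact.

\begin{lemma}[{\cite[Corollary 3.8]{CEFPP}}]\label{lem:shadow}
Let $\nu\ne0$ be radially decreasing with $\rho$ bounded and
$\rho^{-1/(n+1)}$ convex. Let $C\subset\R^N$ be symmetric and convex,
$\theta\in S^{n-1}$ and $y_1,\dots,y_N\in\theta^\perp$. Then
$$t\mapsto\nu\big(([y_1+t_1\theta\cdots y_N+t_N\theta]C)^\circ\big)^{-1}$$
is even and convex on $\R^N$.
\end{lemma}

For a set $A$ of finite measure, $A^*$ is the centered ball of the same
measure. For a density $f$ we put $f^*=\int_0^\infty1_{\{f>s\}^*}\,ds$.
Steiner symmetrization does not increase the measure of symmetric
differences, and finitely many Steiner symmetrizations bring $A$
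arbitrarily close to $A^*$ in this distance \cite{BLL,LL}. By treating the
sets one after another, we can use the same symmetrizations for finitely
many sets.

Finally, let $\Psi\in\F_k$ and let $\eta$ be a smooth probability density
with compact support in $(0,\eps)$. Then $\int\Psi(\cdot+s)\eta(s)\,ds$ is
smooth and belongs to $\F_k$. Hence every $\Psi\in\F_k$ is a locally
uniform limit of smooth functions whose derivatives of orders $0,\dots,k$
are nonnegative on $[0,\infty)$.

\section{A Brunn principle of finite order}

The volumes of parallel sections of a symmetric convex body decrease away
from the origin. The same is then true of integrals of unimodal functions,
and of their integer powers, which are again unimodal. In this section we
show that on $\R^k$ the integer powers may be replaced by any function in
$\F_k$.

\subsection{An identity of Royen type}

Royen \cite{Royen} differentiates the Laplace transform of a vector of
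squared Gaussian variables. This changes the exponent of a determinant from
$-1/2$ to $-3/2$, which is again a Laplace transform, and produces a factor
that is affine in each variable. We apply his idea to Lebesgue measure on a
moving hyperplane.

Let $v_i=(y_i,a_i)\in\R^d\times\R$ for $1\le i\le M$, and assume that the
$y_i$ span $\R^d$. For $w,w',w''\in\R^d$ and $\tau\in\R$, define
$z,\tilde z\in\R^M$ by
$$z_i(w,\tau)=(\ip{y_i}w+\tau a_i)^2,\qquad
\tilde z_i(w,w',w'',\tau)=z_i(w,\tau)+\ip{y_i}{w'}^2+\ip{y_i}{w''}^2.$$
For $J\subset\{1,\dots,M\}$ let $D_J=\prod_{i\in J}(-\partial_i)$. If
$\#J=d+1$, let $\delta_J=\det(v_i:i\in J)^2$.

\begin{lemma}\label{lem:royen}
Let $\Phi\in C_c^\infty(\R^M)$ and $I(\tau)=\int_{\R^d}\Phi(z(w,\tau))\,dw$.
For $0\le\tau_0\le\tau_1$,
\begin{equation}\label{eq:royen}
I(\tau_0)-I(\tau_1)=\frac2{\pi^d}\sum_{\#J=d+1}\delta_J
\int_{\tau_0}^{\tau_1}\tau\int_{\R^{3d}}(D_J\Phi)(\tilde z)\,
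dw\,dw'dw''\,d\tau .
\end{equation}
\end{lemma}

\begin{proof}
We first check \eqref{eq:royen} for $\Phi(z)=e^{-\sum\lambda_iz_i}$ with
all $\lambda_i>0$. Put
$$P=\det\Big(\sum_i\lambda_iy_iy_i^T\Big)>0,\qquad
Q=\det\Big(\sum_i\lambda_iv_iv_i^T\Big)
=\sum_{\#J=d+1}\delta_J\prod_{i\in J}\lambda_i,$$
where the last equality is the Cauchy--Binet formula. By the Schur
complement formula, $\min_w\sum\lambda_iz_i(w,\tau)=\tau^2Q/P$. Therefore
$$I(\tau)=\pi^{d/2}P^{-1/2}e^{-\tau^2Q/P},\qquad
\int_{\R^{3d}}\Phi(\tilde z)=\pi^{3d/2}P^{-3/2}e^{-\tau^2Q/P}.$$
Thus $-I'(\tau)=2\tau\pi^{-d}Q\int\Phi(\tilde z)$. Since
$\sum_J\delta_JD_J\Phi=Q\Phi$, this is \eqref{eq:royen}.

Because the $y_i$ span $\R^d$, both sides of \eqref{eq:royen} are
holomorphic in $\lambda$ on $\{\operatorname{Re}\lambda_i>0\ \forall i\}$,
so they agree there. Now let $\Phi\in C_c^\infty(\R^M)$. Fourier inversion
for $e^{\sum z_j}\Phi(z)$ gives
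$$\Phi(z)=\int_{\R^M}e^{-\sum_j(1+\mathrm i\xi_j)z_j}\,\psi(\xi)\,d\xi$$
with $\psi$ a Schwartz function. For $\lambda_j=1+\mathrm i\xi_j$, the
exponential and its derivatives $D_J$ are bounded by
$(1+|\xi|)^{d+1}e^{-\sum z_j}$. So we may integrate the identity against
$\psi$ and apply Fubini's theorem.
\end{proof}

\subsection{Monotonicity of sections}

\begin{theorem}\label{thm:brunn}
Let $u$ be unimodal on $\R^k$, let $\Psi\in\F_k$, and let
$T:\R^d\times\R\to\R^k$ be linear. Let $B\subset\R^d\times\R$ be nonempty,
closed, convex and symmetric, with bounded sections
$B_\tau=\{w:(w,\tau)\in B\}$. Then
$$\tau\mapsto\int_{B_\tau}\Psi\big(u(T(w,\tau))\big)\,dw$$
is decreasing on $[0,\infty)$.
\end{theorem}

For $\Psi(t)=t$ this is the classical theorem of Brunn, which includes
Anderson's inequality \cite{Anderson}. For $d=1$ and $k=2$ it belongs to
the theory of rearrangement for supermodular integrands; see \cite{BH}.

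\begin{proof}
By \S2 we may assume that $\Psi$ is smooth. We may also assume that
$\pi\neq0$ in \eqref{eq:unimodal}. Draw $\omega_1,\omega_2,\dots$
independently from $\pi/\pi(\Omega)$, and put
$u_m=\frac{\pi(\Omega)}m\sum_{l\le m}1_{K_{\omega_l}}$. By the law of large
numbers, $\EE\,\Psi(u_m(x))\to\Psi(u(x))$ boundedly, at every $x$. It is
therefore enough to treat $u=c\sum_{l=1}^m1_{K_l}$ with $c>0$ and $K_l$
nonempty.

Each $K_l$, and also $B$, is a countable intersection of slabs
$\{|\ip v\cdot|\le1\}$. Since $B_0$ contains no line, the
$\R^d$-components of the normals defining $B$ span $\R^d$. Finitely many of
them already span, and the corresponding slabs have an intersection with
bounded sections. By dominated convergence, we may thus assume that
$$B=\bigcap_{i\in I_0}\{|\ip{v_i}\cdot|\le1\},\qquad
T^{-1}K_l=\bigcap_{i\in I_l}\{|\ip{v_i}\cdot|\le1\}.$$
Here $I_0,\dots,I_m$ is a partition of $\{1,\dots,M\}$, the vectors
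$v_i=(y_i,a_i)$ need not be distinct, and $(y_i)_{i\in I_0}$ spans $\R^d$.
For $i\notin I_0$, the vector $v_i$ lies in the range of the adjoint of
$T$, which has dimension at most $k$. Consequently,
\begin{equation}\label{eq:rank}
\delta_J\ne0\quad\Longrightarrow\quad\#(J\setminus I_0)\le k.
\end{equation}

Let $\chi$ be smooth and decreasing, equal to $1$ on $(-\infty,1]$ and to
$0$ on $[1+\eps,\infty)$. Put
$$\Phi(z)=\prod_{i\in I_0}\chi(z_i)\cdot
\Psi\Big(c\sum_{l=1}^m\prod_{i\in I_l}\chi(z_i)\Big).$$
In $D_J\Phi$ no variable is differentiated twice. Hence $D_J\Phi$ is a sum
of products of factors $c$, $\chi(z_i)$, $-\chi'(z_i)$ and one factor
$\Psi^{(j)}$ with $0\le j\le\#(J\setminus I_0)$. By \eqref{eq:rank},
$\delta_JD_J\Phi\ge0$ for every $J$.

The function $\Phi$ need not have compact support, but \eqref{eq:royen}
still holds for it. Indeed, $\Phi$ vanishes on the open set where
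$z_i>1+\eps$ for some $i\in I_0$. For $\tau\le\tau_1$, the points $z$ and
$\tilde z$ outside this set come from a bounded set of $(w,w',w'')$, and so
they form a bounded set. Multiplying $\Phi$ by a smooth cutoff equal to one
on a large ball therefore changes neither side of \eqref{eq:royen}. We
conclude that $\int\Phi(z(w,\tau))\,dw$ decreases for $\tau\ge0$. Let
$\eps\to0$ and use dominated convergence.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

For a function $F$ on $(\R^n)^N$, a direction $\theta\in S^{n-1}$ and a
matrix $Y=[y_1\cdots y_N]$ with columns in $\theta^\perp$, let
$$F_{\theta,Y}(t)=F(y_1+t_1\theta,\dots,y_N+t_N\theta)\qquad(t\in\R^N).$$
The rearrangement inequality used in \cite{CEFPP}, in the form given in
\cite{Christ,PP12}, asks that $F_{\theta,Y}$ be even and quasi-concave. The
sliding argument of \cite{Rogers,BLL} needs less, and we record what it
gives. We write $\X^*$ for a matrix with independent columns whose
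densities are the rearrangements of those of $\X$.

\begin{proposition}\label{prop:slide}
Let $F\ge0$ be bounded and continuous. Suppose that for all $\theta$ and
$Y$ as above, all $a\in\R^N$ and all boxes $Q=\prod_i[-b_i,b_i]$ with
$b_i>0$,
\begin{equation}\label{eq:slide}
\tau\mapsto\int_{\tau a+Q}F_{\theta,Y}(t)\,dt\quad
\text{is decreasing on }[0,\infty).
\end{equation}
Then $\EE F(\X)\le\EE F(\X^*)$ and $\EE F(\X)\le\EE F(\Z)$.
\end{proposition}

\begin{proof}
We claim that for sets $E_1,\dots,E_N\subset\R$ of finite measure,
$$\int_{E_1\times\dots\times E_N}F_{\theta,Y}\le
\int_{E_1^*\times\dots\times E_N^*}F_{\theta,Y}.$$
As $F$ is bounded, we may assume that each $E_i$ is a finite union of
disjoint closed intervals. Multiply all their midpoints by $\tau$, keeping
their lengths, and let $\tau$ decrease from $1$. The product set is a union
of boxes of the form $\tau a+Q$. By \eqref{eq:slide}, the integral
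increases until two intervals of the same $E_i$ touch. Merge them and start
again. After finitely many steps each $E_i$ is one interval, and $\tau$ can
be taken down to $0$. This proves the claim.

By Fubini's theorem, for sets $A_i\subset\R^n$ of finite measure,
$\int_{A_1\times\dots\times A_N}F$ increases under simultaneous Steiner
symmetrization. Hence
\begin{equation}\label{eq:sets}
\int_{A_1\times\dots\times A_N}F\le\int_{A_1^*\times\dots\times A_N^*}F.
\end{equation}
The first assertion follows by the layer-cake formula.

For the second, tile $\R^n$ by cubes of side $\eps$. In each cube $P$ take
the concentric cube of volume $\PP[X_i\in P]$, which is at most $|P|$. The
union $A_i^\eps$ of these cubes has volume one, and the uniform measure on
it converges weakly to the law of $X_i$ as $\eps\to0$. Since
$(A_i^\eps)^*=D_n$, it remains to pass to the limit in \eqref{eq:sets}.
\end{proof}

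\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $\rho$, or each $\rho_j$, by $\min(\rho,l)1_{(0,l]}$ preserves
the hypotheses. By monotone convergence as $l\to\infty$, we may assume that
$\rho$ is bounded with bounded support. Then
\begin{equation}\label{eq:balls}
\nu(A)=\int|A\cap RB_2^n|\,d\kappa(R)
\end{equation}
for a finite measure $\kappa$ with bounded support. Likewise, $g_j$ is the
increasing limit of the functions $s\mapsto l\int_s^{s+1/l}\min(g_j,l)$, so
we may assume that $g_j$ is bounded and continuous. The left sides of
\eqref{eq:main1} and \eqref{eq:main2} are now of the form $\EE F(\X)$ with
$F$ bounded. By dominated convergence $F$ is continuous; in (i) we use that
a seminorm equals $1$ only on a null set. It remains to check
\eqref{eq:slide}. Fix $\theta,Y,a,Q$, and write points of $\R^n$ as
$x=w+s\theta$ with $w\in\theta^\perp$. Then
$$[y_1+t_1\theta\cdots y_N+t_N\theta]^Tx=Y^Tw+st.$$

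(i) By \eqref{eq:balls}, $F_{\theta,Y}=\Psi\circ G$, where
$$G(t)=\int\!\!\int_{-R}^R\big|\{w\in\theta^\perp:|w|^2\le R^2-s^2,\
h_C(Y^Tw+st)\le1\}\big|\,ds\,d\kappa(R).$$
For fixed $R$ and $s$, the two conditions define a closed symmetric convex
set of pairs $(t,w)$. By Lemma~\ref{lem:brunn}, $G$ is unimodal, and so is
its restriction $u$ to the span $E$ of $C$. Moreover $G(t)=u(P_Et)$, where
$P_E$ is the orthogonal projection. Since $\dim E=k$, we obtain
\eqref{eq:slide} from Theorem~\ref{thm:brunn} with
$$d=N,\qquad T(t,\tau)=P_Et,\qquad B=\{(t,\tau):t-\tau a\in Q\}.$$

Now suppose that $\rho=\rho_1+\dots+\rho_m$ as in the statement, and that
$\Psi\in\F_m$. We may take $\Psi$ smooth. Then $G=G_1+\dots+G_m$, where
each $G_j$ is bounded and continuous, and is even and quasi-concave by
Lemma~\ref{lem:shadow}. The fundamental theorem of calculus, applied in
each variable, gives
$$\Psi(G)=\sum_{J\subset\{1,\dots,m\}}\int_{(0,\infty)^J}
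\Psi^{(\#J)}\Big(\sum_{j\in J}s_j\Big)\prod_{j\in J}1_{\{G_j\ge s_j\}}\,ds,$$
where the term $J=\emptyset$ is $\Psi(0)$. Thus $\Psi\circ G$ is itself
unimodal. Theorem~\ref{thm:brunn}, applied to this function with the
identity in place of $\Psi$, gives \eqref{eq:slide}.

(ii) Let $V$ be uniform on $Q$. Split $Y$, $a$ and $V$ into blocks
$Y^j,a^j,V^j$. The $V^j$ are independent, and each is uniform on a centered
box. For fixed $s$ put
$$\xi_j(w,\tau)=g_j\Big(h_{C_j}\big((Y^j)^Tw+s\tau a^j+sV^j\big)\Big).$$
Then
\begin{equation}\label{eq:average}
\frac1{|Q|}\int_{\tau a+Q}F_{\theta,Y}
=\int\!\!\int_{-R}^R\int_{|w|^2\le R^2-s^2}
\EE\,\Psi\Big(\sum_j\xi_j(w,\tau)\Big)\,dw\,ds\,d\kappa(R).
\end{equation}
For $\lambda>0$, let $S_{j,\lambda}(w,\tau)=\PP[\xi_j(w,\tau)\ge\lambda]$.
The set $\{g_j\circ h_{C_j}\ge\lambda\}$ is closed, convex and symmetric.
By Lemma~\ref{lem:brunn}, $S_{j,\lambda}$ is even, upper semicontinuous and
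quasi-concave on $\theta^\perp\times\R$.

We now represent each $\xi_j$ by its quantile function. For $0<r<1$ let
$$q_{j,r}(w,\tau)=\int_0^{g_j(0)}1_{\{S_{j,\lambda}\ge r\}}(w,\tau)\,
d\lambda .$$
This is a unimodal function of $(w,\tau)$. Since $S_{j,\lambda}$ is
decreasing and left-continuous in $\lambda$, we have $q_{j,r}\ge\lambda$ if
and only if $S_{j,\lambda}\ge r$. So for $r$ uniform on $(0,1)$, the
variable $q_{j,r}(w,\tau)$ has the law of $\xi_j(w,\tau)$. By independence,
$$\EE\,\Psi\Big(\sum_j\xi_j(w,\tau)\Big)
=\int_{(0,1)^m}\Psi\Big(\sum_jq_{j,r_j}(w,\tau)\Big)\,dr_1\cdots dr_m.$$
For fixed $r_1,\dots,r_m$, the sum on the right is unimodal on the
$n$-dimensional space $\theta^\perp\times\R$. Apply Theorem~\ref{thm:brunn}
with $d=n-1$, $k=n$, $T$ the identity and
$B=\{(w,\tau):|w|^2\le R^2-s^2\}$. It follows that the integral over $w$ in
\eqref{eq:average} decreases in $\tau\ge0$, which proves \eqref{eq:slide}.
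\end{proof}

\begin{remark}\label{rem:star}
By the first assertion of Proposition~\ref{prop:slide},
Theorem~\ref{thm:main} also holds with $\X^*$ in place of $\Z$. This
version needs no bound on the densities.
\end{remark}

\section{Proof of Theorem \ref{thm:counter}}

We choose $C$ so that the polar is a thin needle. Its central part will
depend only on differences of the $X_i$, and so will not see the
translation. Conditioning on this part being small pushes one sample point
to the boundary of the ball. There, the translation increases the volume of
the needle on average.

A common dilation of the samples can be absorbed in $C$. So let
$Z_1,\dots,Z_{n+2}$ be independent and uniform on $B_2^n$, and let
$X_i=Z_i+v$ with $|v|=1/2$. Put $\eta=1/(4n)$. For $M\ge1$, let
$C_M\subset\R^{n+2}$ be the symmetric convex body whose support function is
the norm
$$h_{C_M}(t)=\max\Big\{M\max_{j<n}|t_j-t_n|+\eta|t_{n+1}-t_{n+2}|,\
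|t_{n+1}|,\ \frac{|t_n|}M\Big\}.$$
Suppose that \eqref{eq:olddist} holds for $C_M$ and
$\rho=1_{(0,1/2]}+\eps1_{(0,2]}$, for all $M$, $\eps$ and $t$. We derive a
contradiction.

\medskip\noindent\emph{The limit $M\to\infty$.}
For a matrix $\mathbf x=[x_1\cdots x_{n+2}]$, let $u_j=x_j-x_n$ for $j<n$,
and let $V$ be the $(n-1)$-dimensional volume of the parallelotope spanned
by the $u_j$. If $V>0$, let $\theta$ be a unit vector orthogonal to them,
and set
$$\alpha=|\ip{x_{n+1}-x_{n+2}}\theta|,\qquad\beta=|\ip{x_{n+1}}\theta|.$$
For $\alpha,s\in[0,2]$ define
$$W(\alpha,s)=\int_0^s(1-\eta\alpha r)^{n-1}\,dr.$$
Write points of $\R^n$ as $w/M+s\theta$ with $w\in\theta^\perp$. In these
coordinates, the sets $(\mathbf xC_M)^\circ\cap RB_2^n$ stay in a fixed
bounded set. Their indicators converge almost everywhere to that of
$$\Big\{(w,s):\ |s|\le R,\quad\beta|s|\le1,\quad
\max_{j<n}|\ip{u_j}w|\le1-\eta\alpha|s|\Big\}.$$
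Hence, for $\alpha,R\le2$,
\begin{equation}\label{eq:needle}
\lim_{M\to\infty}2^{-n}M^{n-1}\big|(\mathbf xC_M)^\circ\cap RB_2^n\big|
=\frac{W(\alpha,\min(R,1/\beta))}V.
\end{equation}

The matrices $\X$ and $\Z$ have the same $V$, $\theta$ and $\alpha$, with
$V>0$ almost surely and $\alpha\le2$. Their values $\beta_X,\beta_Z$ of
$\beta$ are at most $3/2$. Put $f(\alpha,\beta)=W(\alpha,\min(2,1/\beta))$
and
$$A=\frac{W(\alpha,1/2)}V,\qquad B_X=\frac{f(\alpha,\beta_X)}V,\qquad
B_Z=\frac{f(\alpha,\beta_Z)}V.$$
By \eqref{eq:needle} and our supposition,
$\EE\,\Psi(A+\eps B_X)\le\EE\,\Psi(A+\eps B_Z)$ for all $\eps>0$ and all
bounded, continuous, increasing $\Psi$.

\medskip\noindent\emph{The limit $\eps\to0$.}
Take $\Psi'=\psi\ge0$ continuous with compact support. Since
$0\le B_X,B_Z\le4A$, the difference quotients in $\eps$ are bounded.
Differentiating at $\eps=0$ gives $\EE\,\psi(A)(B_X-B_Z)\le0$. By the
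rotation invariance of $\Z$, this expectation does not depend on the
direction of $v$. Averaging over that direction, we obtain
\begin{equation}\label{eq:contra}
\EE\,\psi(A)H\le0,\qquad
H=\frac{\EE_\zeta f(\alpha,|\beta_Z+\zeta|)-f(\alpha,\beta_Z)}V,
\end{equation}
where $\zeta$ is the first coordinate of a uniform point on
$\frac12S^{n-1}$.

\medskip\noindent\emph{The minimum of $A$.}
Both $A$ and $H$ are continuous functions of
$\mathbf z\in(B_2^n)^{n+2}$ on $\{V>0\}$, and $A\to\infty$ as $V\to0$. The
function $W(\cdot,1/2)$ is strictly decreasing, and $V$ and $\theta$ do not
depend on the last two columns. So $A$ attains its minimum $A_0$ exactly
when $V$ is maximal and $\alpha=2$. This forces
$z_{n+1}=-z_{n+2}=\pm\theta$, and hence $\beta_Z=1$.

For $1/2<\beta<3/2$ we have
$$\partial_\beta f(2,\beta)=-s^2(1-2\eta s)^{n-1},\qquad s=1/\beta.$$
The function $s^2(1-2\eta s)^{n-1}$ is strictly increasing as long as
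$(n+1)\eta s<1$, which holds for $s\le2$. Thus $f(2,\cdot)$ is strictly
convex on $[1/2,3/2]$. Since $\zeta$ is centered and not constant, Jensen's
inequality gives $H>0$ on $\{A=A_0\}$. By compactness, $H>0$ on
$\{A\le A_0+\delta\}$ for some $\delta>0$. Choose $\psi$ vanishing on
$[A_0+\delta,\infty)$ with $\psi(A_0)>0$. Then $\psi(A)H$ is nonnegative,
and it is positive on a nonempty relatively open subset of
$(B_2^n)^{n+2}$. This contradicts \eqref{eq:contra}. \qed

\section{Applications}

As in \cite{CEFPP}, deterministic inequalities follow by letting the sample
grow.

\begin{corollary}\label{cor:lln}
Let $\nu$ be radially decreasing, $C\subset\R^N$ a nonempty symmetric
compact convex set, $g:[0,\infty)\to[0,\infty]$ decreasing and
right-continuous, and $\Psi\in\F_n$. Then
$$\int\Psi\big(\EE\,g(h_{\X C}(x))\big)\,d\nu(x)\le
\int\Psi\big(\EE\,g(h_{\Z C}(x))\big)\,d\nu(x).$$
\end{corollary}

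\begin{proof}
By monotone convergence, we may assume that $g$ is bounded and $\nu$ is
finite. Apply \eqref{eq:main2} to $m$ independent copies of $\X$, with
$C_j=C$ and $g_j=g/m$. Let $m\to\infty$, using the law of large numbers at
each $x$ and dominated convergence.
\end{proof}

To pass from such integrals to volumes, let $\phi_p(s)=(s^p-1)/p$ for
$p\neq0$, and $\phi_0=\log$. These functions are strictly increasing and
vanish at $1$. If $\|\cdot\|:\R^n\setminus\{0\}\to[0,\infty]$ is measurable
and positively homogeneous, polar coordinates give
\begin{equation}\label{eq:volume}
\int_{\R^n}\big(-\phi_p(\|x\|)\big)_+^{n-1}dx=c_p\,|\{\|x\|\le1\}|,\qquad
c_p=n\int_0^1|\phi_p(s)|^{n-1}s^{n-1}ds.
\end{equation}
The constant $c_p$ is positive, and it is finite when $p>-n/(n-1)$.

Our next statement concerns the $q$-th radial sum of polars,
$$K_1^\circ\,\tilde+_q\cdots\tilde+_q\,K_m^\circ
=\Big\{x:\sum_jh_{K_j}(x)^{-q}\ge1\Big\}.$$

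\begin{corollary}\label{cor:radial}
In the setting of Theorem~\ref{thm:main}(ii), for $0<q<n/(n-1)$,
$$\EE\,\big|(\X^1C_1)^\circ\,\tilde+_q\cdots\tilde+_q\,(\X^mC_m)^\circ\big|
\le
\EE\,\big|(\Z^1C_1)^\circ\,\tilde+_q\cdots\tilde+_q\,(\Z^mC_m)^\circ\big|.$$
\end{corollary}

\begin{proof}
In \eqref{eq:main2} take Lebesgue measure, $g_j(s)=s^{-q}$ and
$\Psi(t)=(t-1)_+^{n-1}$. Then use \eqref{eq:volume} with $p=-q$.
\end{proof}

The same choices can be made in Corollary~\ref{cor:lln}. By
Remark~\ref{rem:star}, both corollaries also hold with $\X^*$ in place of
$\Z$. This removes the assumption $n/|p|\in\mathbb N$ from both
inequalities of \cite[Theorem 2.3]{APPS}.

For Theorem~\ref{thm:LZ} we use a truncated $g$, which treats all $p$ at
once and also identifies the extremizers.

\begin{proof}[Proof of Theorem \ref{thm:LZ}]
Let $X$ have law $\mu$, let $Z$ be uniform on $D_n$, and write
$\phi=\phi_p$. For $0<s<1$, the average of $\EE|\ip X\theta|^{-s}$ over the
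sphere is a constant times $\EE|X|^{-s}$, which is finite. So the negative
part of $\phi(|\ip Xx|)$ is integrable for almost every $x$. For these $x$,
$\|x\|_{\mu,p}$ is well defined and
$\EE\,\phi(|\ip Xx|)=\phi(\|x\|_{\mu,p})$.

The set $Z_p^\diamondsuit(\lambda_{D_n})$ is a ball of some radius
$R\in(0,\infty)$. Put $b=Rr_n$. If $|x|=R$, then $|\ip Zx|$ is at most $b$
and has $p$-mean $1$, so $b\ge1$. Define
$$g=(\phi(b)-\phi)_+,\qquad\Psi(t)=(t-\phi(b))_+^{n-1},$$
and
$$H_X(x)=\EE\,g(|\ip Xx|)-\phi(b)=-\EE\,\phi\big(\min(|\ip Xx|,b)\big).$$
Then $H_X(x)\ge-\phi(\|x\|_{\mu,p})$. For $Z$ the truncation has no effect
when $|x|\le R$, so $H_Z(x)=-\phi(|x|/R)$ there. Since $H_Z$ decreases
along rays, $H_Z\le0$ outside this ball. By \eqref{eq:volume} and
Corollary~\ref{cor:lln} with $N=1$ and $C=[-1,1]$,
\begin{equation}\label{eq:chain}
c_p|Z_p^\diamondsuit(\mu)|\le\int(H_X)_+^{n-1}dx\le\int(H_Z)_+^{n-1}dx
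=c_p\,\omega_nR^n.
\end{equation}
This is the inequality.

Suppose that equality holds. Then the first inequality in \eqref{eq:chain}
is an equality between finite integrals. So
$H_X(x)=-\phi(\|x\|_{\mu,p})<\infty$ for almost every
$x\in Z_p^\diamondsuit(\mu)$. As $\phi$ is strictly increasing, each such
$x$ satisfies $|\ip Xx|\le b$ almost surely. Let $K$ be the closed convex
hull of the support of $\mu$ and its reflection in the origin. We have
shown that $Z_p^\diamondsuit(\mu)\subset bK^\circ$ up to a null set, and so
$$|K^\circ|\ge b^{-n}\omega_nR^n=\omega_n^2.$$
In particular, $K$ is bounded. Also $|K|\ge1$, because $\mu(K)=1$ and
$\mu\in\mathcal P_n$. The Blaschke--Santal\'o inequality and its equality
case now show that $K$ is an ellipsoid of volume one. The density of $\mu$
must then equal $1$ almost everywhere on $K$. Conversely,
$|Z_p^\diamondsuit(\mu)|$ is unchanged when $\mu$ is pushed forward by a
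map in $SL_n$, so all these measures give equality.
\end{proof}

Among sets of given volume, a centered ball has the largest measure for
every radially decreasing $\nu$. Hence also
$\nu(Z_p^\diamondsuit(\mu))\le\nu(Z_p^\diamondsuit(\lambda_{D_n}))$ for all
$p>-1$, which was obtained for $p\ge1$ in \cite[\S5]{CEFPP}.

\begin{remark}\label{rem:plane}
For $n=2$, Corollary~\ref{cor:lln} fails with $\F_1$ in place of $\F_2$,
and therefore so does Theorem~\ref{thm:main}(ii). Indeed, with
$g=1_{[0,1)}$ it would imply that the disc maximizes the area of
$\{x:\PP[|\ip Xx|\le1]>u\}$ for each $u\in(0,1)$. For the disc and
$|x|\ge\sqrt\pi$, this probability is
$\frac2\pi(\arcsin s+s\sqrt{1-s^2})$ with $s=\sqrt\pi/|x|$. The area is
thus $16u^{-2}-\pi^2/3+o(1)$ as $u\to0$. For the square $[-1/2,1/2]^2$ and
$x=(a,b)$ with $a\ge b>0$ and $a+b\ge2$, the probability is
$$\frac2a-\frac1{ab}\Big(1-\frac{a-b}2\Big)_+^2.$$
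The area is then
$$16u^{-2}-8\int_0^2\tfrac12\big(1-\tfrac c2\big)^2dc+o(1)
=16u^{-2}-\tfrac83+o(1),$$
which is larger for small $u$.
\end{remark}

\end{document}
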